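\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Improved Beckner's inequality and the Sobolev product law]{An improved Beckner's inequality on $\mathbb{S}^n$\\ and the sharp Sobolev product law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Beckner's inequality bounds the volume of a conformal metric $e^{2u}g_0$ on $\s^n$ by the critical energy of $u$. We prove that the same energy bounds the total $Q$-curvature of every order $2\gamma\in(0,n)$, with the sharp constant. This holds for all $n\ge1$, with no assumption on symmetry, curvature or center of mass. Each of these inequalities implies Beckner's, and they are ordered by a monotonicity formula. They follow from our second result, which gives the best constant and all extremals in the product law $\dot H^a\cdot\dot H^b\subset\dot H^{a+b-n/2}$ in its whole range. As a further consequence we obtain sharp comparisons between total $Q$-curvatures of different orders.
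\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper is concerned with the functional
\begin{equation}\label{functional}
J_\alpha(u)=\frac{\alpha}{2}\int_{\s^n}(P_nu)u\,dw+(n-1)!\int_{\s^n}u\,dw-\frac{(n-1)!}{n}\ln\int_{\s^n}e^{nu}dw
\end{equation}
on $H^{\frac n2}(\s^n)$, $n\ge1$. Here $dw$ is the volume form of the round metric $g_0$, scaled to have total mass one. For $-\frac n2<\gamma\le\frac n2$, the conformally covariant operator $P_{2\gamma}$ acts on spherical harmonics of degree $k$ as multiplication by
\[
\frac{\Gamma(k+\frac n2+\gamma)}{\Gamma(k+\frac n2-\gamma)} .
\]
Thus $P_2$ is the conformal Laplacian when $n\ge2$, and $P_n$ is the Paneitz operator. Put
\[
\B(u)=\int_{\s^n}u\,dw+\frac1{2(n-1)!}\int_{\s^n}(P_nu)u\,dw .
\]
Beckner's inequality \cite{Beckner} says that $J_1\ge0$, that is,
\begin{equation}\label{beckner}
\int_{\s^n}e^{nu}dw\le e^{n\B(u)} .
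\end{equation}
The cases $n=1$ and $n=2$ are due to Lebedev--Milin and Onofri \cite{Onofri}. Equality holds exactly for
\begin{equation}\label{bubble}
u(\xi)=-\ln(1-\zeta\cdot\xi)+C,\qquad \zeta\in\R^{n+1},\ |\zeta|<1,\ C\in\R .
\end{equation}

Much work has gone into improving \eqref{beckner} by lowering $\alpha$ when the center of mass of $e^{nu}dw$ is at the origin; see Chang and Yang \cite{CY}. Gui and Moradifam \cite{GM} reached the optimal value $\alpha=\frac12$ on $\s^2$. Gui, Hu and Xie \cite{GHX} obtained explicit values of $\alpha$, and a first Szeg\"o limit theorem, for axially symmetric functions on $\s^6$ and $\s^8$. Recently Gui, Li, Wei and Ye \cite{GLWY} proved $J_{1/2}\ge0$ under the constraint for all $n\ge3$, and the critical points of $J_\alpha$, $\alpha\ge\frac12$, were classified in \cite{GHLWXY}.

These results estimate integrals of the exponential of $u$. The exponentiation inequalities of Lebedev and Milin, where the subject began, also estimate its derivatives. If $\varphi(z)=\sum_{k\ge1}a_kz^k$ and $e^{s\varphi(z)}=\sum_{k\ge0} b_kz^k$ with $s>0$, then
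\begin{equation}\label{LM}
\sum_{k\ge0}\frac{k!}{(s)_k}|b_k|^2\le\exp\Big(s\sum_{k\ge1}k|a_k|^2\Big),
\end{equation}
where $(s)_k=s(s+1)\cdots(s+k-1)$; see \cite[Chapter 5]{Duren} and \cite{Burbea}. For $s<1$ the left side is a Sobolev norm of positive order. Our first aim is to prove the counterpart of \eqref{LM} on $\s^n$.

Write $f=\sum_k f_{(k)}$ for the expansion in spherical harmonics. For $0<s<n$, let $\HH_s$ be the space $H^{\frac n2-s}(\s^n)$ with the norm
\begin{equation}\label{norm}
\|f\|_s^2=\sum_{k=0}^\infty\frac{(n-s)_k}{(s)_k}\int_{\s^n}f_{(k)}^2\,dw
=\frac{\Gamma(s)}{\Gamma(n-s)}\int_{\s^n}(P_{n-2s}f)f\,dw .
\end{equation}
Note that $\|1\|_s=1$ and that $\|\cdot\|_{n/2}$ is the $L^2$ norm.

\begin{theorem}\label{main}
Let $n\ge1$ and $0<s<n$. For every $u\in H^{\frac n2}(\s^n)$ we have $e^{su}\in\HH_s$ and
\begin{equation}\label{improved}
\|e^{su}\|_s\le e^{s\B(u)} .
\end{equation}
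Equality holds if and only if $u$ has the form \eqref{bubble}.
\end{theorem}

For $s=\frac n2$ this is \eqref{beckner}. For $s>\frac n2$ it follows from \eqref{beckner} and Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Lieb}. The new range is $s<\frac n2$. There the sharp Sobolev inequality $\|f\|_{L^{n/s}}\le\|f\|_s$ of \cite{Lieb,Beckner} gives
\begin{equation}\label{chain}
\Big(\int_{\s^n}e^{nu}dw\Big)^{\frac1n}\le\|e^{su}\|_s^{\frac1s}\le e^{\B(u)},
\end{equation}
so each of the inequalities \eqref{improved} strengthens \eqref{beckner}. For example, $s=\frac n2-1$ with $n\ge3$ gives
\[
\int_{\s^n}e^{(n-2)u}\Big(1+\frac{n-2}{n}|\nabla u|^2\Big)dw\le e^{(n-2)\B(u)} .
\]
The first Szeg\"o limit theorem of \cite{CG,GHX} belongs to the same family. At $s=n+1$ the series in \eqref{norm} equals $(\int f\,dw)^2-\sum_i(\int f\xi_i\,dw)^2$, and the square of \eqref{improved} is that theorem for the function $\frac{n+1}{n}u$.

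We deduce Theorem \ref{main} from a sharp multiplication theorem.

\begin{theorem}\label{product}
Let $n\ge1$, $s,t>0$ and $s+t<n$. Multiplication extends continuously to a map $\HH_s\times\HH_t\to\HH_{s+t}$, and
\begin{equation}\label{prod}
\|fg\|_{s+t}\le\|f\|_s\|g\|_t .
\end{equation}
For nonzero $f,g$, equality holds if and only if
\[
f=c_1(1-\zeta\cdot\xi)^{-s},\qquad g=c_2(1-\zeta\cdot\xi)^{-t}
\]
for some constants $c_1,c_2$ and one point $\zeta$ with $|\zeta|<1$.
\end{theorem}

By stereographic projection (see \eqref{stereo}), \eqref{prod} is equivalent to
\[
\|FG\|^2_{\dot H^{\frac n2-s-t}}\le\frac{\Gamma(s)\Gamma(t)\Gamma(n-s-t)}{|\s^n|\,\Gamma(n-s)\Gamma(n-t)\Gamma(s+t)}\,
\|F\|^2_{\dot H^{\frac n2-s}}\|G\|^2_{\dot H^{\frac n2-t}}
\]
on $\R^n$. This is the classical product law \cite[Chapter 2]{BCD} with its best constant. When $s,t\le\frac n2\le s+t$, the sharp form follows from H\"older's inequality and \cite{Lieb}. Outside this range it is, to our knowledge, new.

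Next we show that \eqref{beckner} and \eqref{improved} are parts of one monotonicity formula.

\begin{theorem}\label{monotone}
Let $u\in H^{\frac n2}(\s^n)$ and $0\not\equiv f\in C^\infty(\s^n)$. Then
\[
s\longmapsto e^{-s\B(u)}\|e^{su}f\|_s
\]
is nonincreasing on $(0,n)$. It is strictly decreasing unless $u$ has the form \eqref{bubble}.
\end{theorem}

To state the geometric meaning, let $g=e^{2u}g_0$ be smooth, $|\gamma|<\frac n2$ and $s=\frac n2-\gamma$. The operator of $g$ is $P^g_{2\gamma}=e^{-(n-s)u}P_{2\gamma}e^{su}$. Scale $g$ so that $\B(u)=0$. Then Theorem \ref{monotone} says that $P^g_{2\gamma}/P_{2\gamma}(1)$ increases with $\gamma$ as a quadratic form on $L^2(dv_g)$, just as it does on the round sphere.

The $Q$-curvature of order $2\gamma$ is $Q^g_{2\gamma}=s^{-1}P^g_{2\gamma}1$, and its normalized total is
\begin{equation}\label{totalQ}
\Q_{2\gamma}(g):=\frac{\int Q^g_{2\gamma}\,dv_g}{\int Q^{g_0}_{2\gamma}\,dv_{g_0}}=\|e^{su}\|_s^2 .
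\end{equation}
In particular, $\Q_0$ is the normalized volume and $\Q_2$ is the normalized total scalar curvature. Ge, Wang and Wei \cite{GWW} bounded $\Q_2$ sharply by $\Q_4$ for $n\ge5$ under a positivity assumption on the scalar curvature, and gave a Moser--Trudinger version for $n=4$. They conjectured analogous inequalities for other orders. Theirs is the closest earlier work that we know. We have the following result, with no curvature assumption.

\begin{theorem}\label{Qcomp}
Let $0\le\gamma'<\gamma<\frac n2$ and $\theta=\frac{n-2\gamma'}{n-2\gamma}$. Let $g=e^{2u}g_0$ be smooth.
\begin{itemize}
\item[(1)] $\Q_{2\gamma}(g)^{\frac1{n-2\gamma}}\le e^{\B(u)}$.
\item[(2)] If $\theta$ is an integer, then $\Q_{2\gamma'}(g)^{\frac1{n-2\gamma'}}\le\Q_{2\gamma}(g)^{\frac1{n-2\gamma}}$.
\item[(3)] If $\theta$ is not an integer and $\gamma'\ge2\theta+\frac12$, then $\Q_{2\gamma'}(g)$ is unbounded on a family of metrics on which $\Q_{2\gamma}(g)$ is bounded.
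\end{itemize}
Equality holds in {\rm(1)} or {\rm(2)} if and only if $u$ has the form \eqref{bubble}.
\end{theorem}

Part (1) settles the comparison of the critical order with every lower order. Part (2) covers all integers $\gamma'<\gamma$ when $\gamma$ is the largest integer below $\frac n2$. Part (3) applies, for instance, to $(\gamma,\gamma')=(4,3)$ and $n\ge16$. We do not decide the case in which $\theta$ is not an integer and $0<\gamma'<2\theta+\frac12$.

Let us describe the method. Inequality \eqref{LM} can be proved by restricting a Hilbert tensor product to the diagonal, as in Aronszajn's theorem on products of reproducing kernels \cite{Aronszajn,Burbea}. For Sobolev spaces such restrictions are studied in \cite{Beckner2,Zhang}. They cannot give \eqref{prod}: the tensor $1\otimes1+\varepsilon\sum_i\xi_i\otimes\xi_i$ has norm $1+O(\varepsilon^2)$ and restricts to the constant $1+\varepsilon$. Symmetric decreasing rearrangement does not apply either, since derivatives occur on both sides of \eqref{prod}.

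Instead we replace the Fourier transforms of an extremal by their moduli. This device, and the use of its equality case to obtain symmetry, come from the work of Lenzmann and his collaborators \cite{BL,BLS,LS}. Here it shows that an extremal is symmetric about a point in \emph{every} stereographic chart. We then play this symmetry against conformal invariance, in the spirit of \cite{Lieb,CL,FL}. Neither \eqref{beckner} nor the sharp inequalities of \cite{Lieb} are used in the proofs of Theorems \ref{main}--\ref{Qcomp}.

The paper is arranged in the following way. Section 2 collects preliminaries and proves that \eqref{prod}, written as a trilinear inequality, has extremals. In Section 3 we classify them and prove Theorem \ref{product}. Section 4 contains the proofs of Theorems \ref{main} and \ref{monotone}, and Section 5 that of Theorem \ref{Qcomp}. A Littlewood--Paley estimate is proved in Appendix A.

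\section{Preliminaries and existence of extremals}

Functions and distributions in physical space are real valued. We use the Fourier transform $\hat F(y)=\int F(x)e^{-ix\cdot y}dx$. For $|\gamma|<\frac n2$, the Hilbert space $\dot H^\gamma=\dot H^\gamma(\R^n)$ consists of the tempered distributions with $\hat F\in L^1_{loc}$ and
\[
\|F\|^2_{\dot H^\gamma}=(2\pi)^{-n}\int_{\R^n}|y|^{2\gamma}|\hat F(y)|^2dy<\infty .
\]
Both $C_c^\infty(\R^n)$ and $\D=\{F:\hat F\in C_c^\infty(\R^n\setminus\{0\})\}$ are dense in it.

By \eqref{norm}, the pairing $\int fh\,dw$ identifies the dual of $\HH_s$ isometrically with $\HH_{n-s}$. We recall the conformal covariance of these spaces; see \cite{Lieb,Beckner,Branson}. Let $\phi$ be a M\"obius transformation of $\s^n$ and $|\phi'|=|\det d\phi|^{1/n}$. Then
\[
\pi_s(\phi)f=|\phi'|^s\,f\circ\phi
\]
is an isometry of $\HH_s$. The functions $|\phi'|$ are exactly the functions $\sqrt{1-|\zeta|^2}/(1-\zeta\cdot\xi)$ with $|\zeta|<1$.

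For $p\in\s^n$, identify $p^\perp$ with $\R^n$ and let
\[
S_p(x)=\frac{2x+(|x|^2-1)p}{1+|x|^2},\qquad F(x)=\Big(\frac2{1+|x|^2}\Big)^sf(S_p(x)).
\]
The space $C_c^\infty(\s^n\setminus\{p\})$ is dense in $\HH_s$. The map $f\mapsto F$ extends from it to an isomorphism of $\HH_s$ onto $\dot H^{\frac n2-s}$, and
\begin{equation}\label{stereo}
\|F\|^2_{\dot H^{\frac n2-s}}=|\s^n|\frac{\Gamma(n-s)}{\Gamma(s)}\|f\|_s^2 .
\end{equation}
We call $F$ the \emph{representative of $f$ in the chart $p$}.

In this section and the next we fix
\[
s_1,s_2,s_3>0,\qquad s_1+s_2+s_3=n .
\]
We always have $f_i\in\HH_{s_i}$ and $F_i\in\dot H^{\frac n2-s_i}$, and we write $\|F_i\|$ for the norm in the latter space. Define
\begin{equation}\label{T}
T(F_1,F_2,F_3)=(2\pi)^{-2n}\iint\hat F_1(y)\hat F_2(z)\hat F_3(-y-z)\,dy\,dz .
\end{equation}
For Schwartz functions, $T(F_1,F_2,F_3)=\int F_1F_2F_3\,dx$.

Choose an even real function $\psi\in C_c^\infty$, supported in $\{\frac12\le|y|\le2\}$, with $\sum_{j\in\mathbb Z}\psi(2^{-j}y)=1$ for $y\ne0$. Let $\Delta_j$ be the Fourier multiplier $\psi(2^{-j}y)$, and put
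\[
[F_i]=\sup_j2^{-js_i}\|\Delta_jF_i\|_{L^\infty}.
\]
The Cauchy--Schwarz inequality gives $[F_i]\le C\|F_i\|$. For $F_1,F_2,F_3\in\D$ we have
\begin{equation}\label{refined}
|T(F_1,F_2,F_3)|\le C\big([F_1]\|F_2\|\|F_3\|+\|F_1\|[F_2]\|F_3\|+\|F_1\|\|F_2\|[F_3]\big).
\end{equation}
This is a standard paraproduct estimate \cite{BCD}, of the type introduced in \cite{GMO}. Its proof is given in Appendix A.

\begin{lemma}\label{forms}
\begin{itemize}
\item[(1)] For all $F_i\in\dot H^{\frac n2-s_i}$, the integral \eqref{T} converges absolutely and \eqref{refined} holds.
\item[(2)] The form $\Lambda(f_1,f_2,f_3)=\int_{\s^n}f_1f_2f_3\,dw$ extends from smooth functions to a bounded form on $\HH_{s_1}\times\HH_{s_2}\times\HH_{s_3}$. It is invariant under $f_i\mapsto\pi_{s_i}(\phi)f_i$, and in every chart
\begin{equation}\label{LT}
|\s^n|\,\Lambda(f_1,f_2,f_3)=T(F_1,F_2,F_3).
\end{equation}
\item[(3)] If one argument of $\Lambda$ is fixed, another tends weakly to zero and the third stays bounded, then $\Lambda\to0$.
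\end{itemize}
\end{lemma}

\begin{proof}
(1) Approximate $|\hat F_i|$, both in $L^2(|y|^{n-2s_i}dy)$ and almost everywhere, by even nonnegative functions in $C_c^\infty(\R^n\setminus\{0\})$. Then \eqref{refined} and Fatou's lemma give
\[
\iint|\hat F_1(y)\hat F_2(z)\hat F_3(-y-z)|\,dy\,dz\le C\|F_1\|\|F_2\|\|F_3\|.
\]
So $T$ is bounded, and \eqref{refined} extends by density.

(2) Fix $p$. For $f_i\in C_c^\infty(\s^n\setminus\{p\})$, \eqref{LT} is a change of variables, because $\sum s_i=n$. If two arguments of $\Lambda$ are smooth, then $\Lambda$ is continuous in the third. We may therefore remove the support condition from one argument at a time, and \eqref{LT} holds for all smooth $f_i$. Boundedness follows from (1). Invariance is again a change of variables for smooth functions, and extends by density.

(3) Say $f_1$ is fixed and $f_2^m\rightharpoonup0$. By boundedness we may assume that $f_1$ is smooth. Then $f_1f_2^m\rightharpoonup0$ in $\HH_{s_2}$. This space embeds compactly in $\HH_{s_1+s_2}$, which is the dual of $\HH_{s_3}$. The claim follows.
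\end{proof}

Let $M$ be the supremum of $\Lambda(f_1,f_2,f_3)$ over all triples with $\|f_i\|_{s_i}=1$. Constants show that $M\ge1$. A normalized triple attaining $M$ is called \emph{extremal}.

\begin{proposition}\label{exist}
An extremal triple exists.
\end{proposition}

\begin{proof}
Take a normalized maximizing sequence $(f_1^m,f_2^m,f_3^m)$, with representatives $F_i^m$ in a fixed chart. By \eqref{refined}, after passing to a subsequence and relabeling, there are $c>0$, $j_m\in\mathbb Z$ and $x_m\in\R^n$ such that
\[
2^{-j_ms_1}|\Delta_{j_m}F_1^m(x_m)|\ge c .
\]
Replace each $F_i^m$ by $2^{-j_ms_i}F_i^m(x_m+2^{-j_m}\,\cdot\,)$. This changes neither the norms nor $T$, and now $|\Delta_0F_1^m(0)|\ge c$. Since $F\mapsto\Delta_0F(0)$ is a bounded linear functional, along a subsequence $f_i^m\rightharpoonup f_i$ with $f_1\neq0$.

Write $f_i^m=f_i+r_i^m$ and $a_i=\|f_i\|_{s_i}$. Then $\|r_i^m\|_{s_i}\to b_i:=(1-a_i^2)^{1/2}$. When we expand $\Lambda(f_1^m,f_2^m,f_3^m)$, the six mixed terms tend to zero by Lemma \ref{forms}(3). Hence
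\[
M=\Lambda(f_1,f_2,f_3)+\lim_{m\to\infty}\Lambda(r_1^m,r_2^m,r_3^m)\le M(a_1a_2a_3+b_1b_2b_3).
\]
Since $a_2a_3+b_2b_3\le1$, this forces $\max(a_1,b_1)=1$. As $a_1>0$, we get $b_1=0$. Therefore $\Lambda(f_1,f_2,f_3)=M$ and $a_1=a_2=a_3=1$.
\end{proof}

\section{Classification of extremals}

The key step is the following symmetry property.

\begin{proposition}\label{symmetry}
Let $(f_1,f_2,f_3)$ be extremal, and let $F_i$ be the representatives in any chart $p$. Then there is $a\in\R^n$ such that
\[
F_i(a+x)=F_i(a-x),\qquad i=1,2,3,
\]
in the sense of distributions.
\end{proposition}

\begin{proof}
Put $A_i=|\hat F_i|$. Since $F_i$ is real, $A_i$ is even. So $A_i$ is the Fourier transform of a real distribution $F_i^\sharp$ with $\|F_i^\sharp\|=\|F_i\|$. By \eqref{T},
\[
T(F_1,F_2,F_3)\le T(F_1^\sharp,F_2^\sharp,F_3^\sharp).
\]
By extremality this is an equality. Thus $(F_1^\sharp,F_2^\sharp,F_3^\sharp)$ also represents an extremal triple, and
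\begin{equation}\label{phase}
\hat F_1(y)\hat F_2(z)\hat F_3(-y-z)\ge0\qquad\text{for a.e. }(y,z).
\end{equation}

\emph{Step 1: $A_i>0$ almost everywhere.} The linear functional $T(F_1^\sharp,F_2^\sharp,\cdot\,)$ attains its norm in the direction of $F_3^\sharp$. It is therefore a positive multiple of the inner product with $F_3^\sharp$. Testing against $\D$, we obtain
\begin{equation}\label{EL}
(A_1*A_2)(y)=c\,|y|^{n-2s_3}A_3(y)\quad\text{a.e.},\qquad c>0 .
\end{equation}
The same holds for every permutation of the indices.

The function $A_1*A_2:\R^n\to[0,\infty]$ is even. It is also lower semicontinuous, being the increasing limit of the convolutions of bounded, compactly supported truncations. So $\Omega_3=\{A_1*A_2>0\}$ is open and $\Omega_3=-\Omega_3$. By \eqref{EL}, $\Omega_3$ agrees with $\{A_3>0\}$ up to a null set; in particular it is nonempty. Define $\Omega_1$ and $\Omega_2$ in the same way.

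If $y\in\Omega_1$ and $z\in\Omega_2$, then $A_1(y+h)A_2(z-h)>0$ for almost every small $h$. Hence $\Omega_1+\Omega_2\subset\Omega_3$. Likewise $\Omega_3+\Omega_2\subset\Omega_1$, so
\[
\Omega_1+(\Omega_2+\Omega_2)\subset\Omega_1 .
\]
The set $\Omega_2+\Omega_2=\Omega_2-\Omega_2$ contains a ball centered at the origin. Iterating the inclusion gives $\Omega_1=\R^n$. The same argument applies to $\Omega_2$ and $\Omega_3$.

\emph{Step 2: the phases are linear.} By Step 1, $\varphi_i=\hat F_i/A_i$ is defined almost everywhere. It has modulus one and satisfies $\varphi_i(-y)=\overline{\varphi_i(y)}$. Thus \eqref{phase} becomes
\begin{equation}\label{pexider}
\varphi_1(y)\varphi_2(z)=\varphi_3(y+z)\qquad\text{for a.e. }(y,z).
\end{equation}
Choose $\chi\in C_c^\infty$ with $\int\chi\varphi_2\neq0$. Multiplying \eqref{pexider} by $\chi(z)$ and integrating in $z$ shows that $\varphi_1$ agrees almost everywhere with a continuous function. The same is true of $\varphi_2$, and then of $\varphi_3$ by \eqref{pexider}. For these continuous representatives, \eqref{pexider} holds everywhere.

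Setting $y=0$ or $z=0$, we see that $\varphi=\varphi_i/\varphi_i(0)$ does not depend on $i$, and that $\varphi(y+z)=\varphi(y)\varphi(z)$. So $\varphi(y)=e^{-ia\cdot y}$ for some $a\in\R^n$. The Fourier transform of $F_i(a+\cdot\,)$ is then $\varphi_i(0)A_i$, which is even.
\end{proof}

To compare different charts we use the center of mass, as in Hersch \cite{Hersch}. A finite measure $\mu$ on $\s^n$ is called \emph{centered} if $\int\xi\,d\mu=0$.

\begin{lemma}\label{center}
Let $\mu\neq0$ be a centered, absolutely continuous, nonnegative measure. Every M\"obius transformation that preserves $\mu$ belongs to $O(n+1)$.
\end{lemma}

\begin{proof}
By the polar decomposition of the M\"obius group, the transformation is $R\circ\delta$. Here $R\in O(n+1)$, and $\delta$ is the dilation $x\mapsto\lambda x$, $\lambda\ge1$, in some chart $e\in\s^n$. The push-forward $\delta_*\mu=(R^{-1})_*\mu$ is centered. If $\lambda>1$, then $\delta(\xi)\cdot e>\xi\cdot e$ for all $\xi\ne\pm e$, and so
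\[
0=\int\delta(\xi)\cdot e\,d\mu>\int\xi\cdot e\,d\mu=0 .
\]
Hence $\lambda=1$.
\end{proof}

\begin{proposition}\label{classify}
We have $M=1$. Every extremal triple has the form $f_i=\pm|\phi'|^{s_i}$, with one M\"obius transformation $\phi$.
\end{proposition}

\begin{proof}
Let $(f_1,f_2,f_3)$ be extremal. After relabeling, $s_1<\frac n2$. By the Sobolev embedding,
\[
d\mu=|f_1|^{n/s_1}dw
\]
is a finite nonzero measure. If the triple is replaced by $(\pi_{s_i}(\phi)f_i)_i$, it remains extremal and $\mu$ is replaced by its pull-back under $\phi$.

We first arrange that $\mu$ is centered. Fix a chart $p_0$. By Proposition \ref{symmetry} and a translation, we may assume that $F_1$ is even. Then $\int\xi\,d\mu$ is parallel to $p_0$, and it remains so under the dilations $F_i\mapsto\lambda^{s_i}F_i(\lambda\,\cdot\,)$. As $\lambda$ goes from $0$ to $\infty$, the number $\int\xi\cdot p_0\,d\mu$ moves continuously from $\mu(\s^n)$ to $-\mu(\s^n)$. So $\mu$ is centered for a suitable $\lambda$.

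Now let $p\in\s^n$ be arbitrary, and let $a$ be given by Proposition \ref{symmetry} in the chart $p$. The map $x\mapsto2a-x$ defines a M\"obius transformation $\iota_p$ that fixes $p$ and satisfies
\[
\pi_{s_i}(\iota_p)f_i=f_i,\qquad i=1,2,3 .
\]
In particular, $\iota_p$ preserves $\mu$. By Lemma \ref{center} it is orthogonal, so it also fixes $-p=S_p(0)$. This means that $a=0$, that is,
\[
\iota_p(\xi)=2(\xi\cdot p)p-\xi .
\]
The products $\iota_p\iota_q$, $p,q\in\s^n$, include all rotations in two-dimensional planes, and these generate $SO(n+1)$. Thus each $f_i$ is rotation invariant, hence equal to $\pm1$. It follows that $M=1$. Undoing the M\"obius transformation gives the stated form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Take $(s_1,s_2,s_3)=(s,t,n-s-t)$. Define $fg\in\HH_{s+t}$ as the functional $\Lambda(f,g,\cdot\,)$ on $\HH_{n-s-t}$. By Propositions \ref{exist} and \ref{classify}, its norm is at most $\|f\|_s\|g\|_t$.

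Suppose that equality holds and $\|f\|_s=\|g\|_t=1$. The norm of the functional is attained at a unit vector $h$, and $(f,g,h)$ is extremal. So $f=\pm|\phi'|^s$ and $g=\pm|\phi'|^t$. Conversely, $|\phi'|^s$, $|\phi'|^t$ and their product $|\phi'|^{s+t}$ have norm one in their respective spaces.
\end{proof}

\begin{remark}\label{pointwise}
If $f\in\HH_s$ and $g\in\HH_t$ also belong to $L^2$, then $fg$ is their pointwise product. Indeed, the partial sums of their spherical harmonic expansions converge both in $L^2$ and in $\HH_s$, respectively $\HH_t$.
\end{remark}

\section{The improved Beckner's inequality}

The functional $\B$ arises as the derivative of the norms \eqref{norm} at $s=0$. This is the limit that Beckner \cite{Beckner} and Branson \cite{Branson} use to pass from subcritical to critical inequalities.

\begin{lemma}\label{limit}
For $u\in C^\infty(\s^n)$,
\[
\|e^{\varepsilon u}\|_\varepsilon^2=1+2\varepsilon\B(u)+o(\varepsilon)\qquad\text{as }\varepsilon\to0^+ .
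\]
\end{lemma}

\begin{proof}
Let $v_\varepsilon=(e^{\varepsilon u}-1)/\varepsilon$, which tends to $u$ in $C^\infty$. By \eqref{norm},
\[
\|e^{\varepsilon u}\|_\varepsilon^2=\Big(\int_{\s^n}e^{\varepsilon u}dw\Big)^2+\varepsilon\sum_{k\ge1}m_k(\varepsilon)\int_{\s^n}(v_\varepsilon)_{(k)}^2\,dw,
\qquad m_k(\varepsilon)=\frac{(n-\varepsilon)_k}{(1+\varepsilon)_{k-1}} .
\]
We have $0<m_k(\varepsilon)\le m_k(0)$ and $m_k(\varepsilon)\to m_k(0)$. Moreover,
\[
m_k(0)=\frac{1}{(n-1)!}\frac{\Gamma(k+n)}{\Gamma(k)}
\]
is the eigenvalue of $P_n/(n-1)!$ in degree $k$. Since $v_\varepsilon\to u$ in $H^{\frac n2}$, dominated convergence shows that the sum tends to $\frac1{(n-1)!}\int(P_nu)u\,dw$. The first term equals $1+2\varepsilon\int u\,dw+O(\varepsilon^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $u$ be smooth. Applying \eqref{prod} $N-1$ times and then Lemma \ref{limit}, we find
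\[
\|e^{su}\|_s\le\|e^{su/N}\|_{s/N}^N=\Big(1+\frac{2s\B(u)}{N}+o\Big(\frac1N\Big)\Big)^{\frac N2}.
\]
Letting $N\to\infty$ proves \eqref{improved}.

For general $u$, take smooth $u_m\to u$ in $H^{\frac n2}$ and almost everywhere. The case $s=\frac n2$, applied to multiples of $u_m$, shows that $e^{u_m}$ is bounded in every $L^q$ with $q<\infty$. Hence $e^{su_m}\to e^{su}$ in $L^2$. Since $\B(u_m)\to\B(u)$, Fatou's lemma in the series \eqref{norm} gives $e^{su}\in\HH_s$ and \eqref{improved}.

By Remark \ref{pointwise}, \eqref{prod} and \eqref{improved},
\[
\|e^{su}\|_s\le\|e^{su/2}\|_{s/2}^2\le e^{s\B(u)} .
\]
So equality in \eqref{improved} forces equality in \eqref{prod} for $f=g=e^{su/2}$. By Theorem \ref{product}, $u$ has the form \eqref{bubble}.

Conversely, a function of the form \eqref{bubble} can be written as $u=\ln|\phi'|+c$. Then $\|e^{su}\|_s=e^{sc}$ for all $s$, and Lemma \ref{limit} gives $\B(u)=c$. Thus equality holds.
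\end{proof}

\begin{proof}[Proof of Theorem \ref{monotone}]
Let $0<s<t<n$ and $\tau=t-s$. By Theorem \ref{main} and its proof, $e^{\tau u}\in\HH_\tau\cap L^2$ and $e^{su}f\in\HH_s\cap L^2$. Therefore
\[
\|e^{tu}f\|_t\le\|e^{\tau u}\|_\tau\|e^{su}f\|_s\le e^{\tau\B(u)}\|e^{su}f\|_s .
\]
Since $e^{su}f\not\equiv0$, the second inequality is strict unless $u$ has the form \eqref{bubble}.
\end{proof}

Theorem \ref{main} also shows that the deficit in Beckner's inequality controls the deficit in every sharp Sobolev inequality.

\begin{corollary}\label{deficit}
Let $0<s<\frac n2$, and let $u\in H^{\frac n2}(\s^n)$ satisfy $\int_{\s^n}e^{nu}dw=1$. Then
\[
\exp\Big(\frac{2s\,J_1(u)}{(n-1)!}\Big)-1\ \ge\ \|e^{su}\|_s^2-\|e^{su}\|_{L^{n/s}}^2 .
\]
\end{corollary}

\begin{proof}
Under the normalization, $J_1(u)=(n-1)!\,\B(u)$ and $\|e^{su}\|_{L^{n/s}}=1$. Now apply \eqref{improved}.
\end{proof}

\section{Total $Q$-curvatures}

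\begin{proof}[Proof of Theorem \ref{Qcomp}]
Put $s=\frac n2-\gamma$ and $f=e^{su}$. Then $\theta s=\frac n2-\gamma'$, and \eqref{totalQ} gives
\[
\Q_{2\gamma}(g)^{\frac1{n-2\gamma}}=\|f\|_s^{\frac1s},\qquad
\Q_{2\gamma'}(g)^{\frac1{n-2\gamma'}}=\|f^\theta\|_{\theta s}^{\frac1{\theta s}} .
\]
Part (1) and its equality case are Theorem \ref{main}.

(2) Here $\theta\ge2$. Repeated use of \eqref{prod} gives
\[
\|f^\theta\|_{\theta s}\le\|f^2\|_{2s}\|f\|_s^{\theta-2}\le\|f\|_s^\theta .
\]
If equality holds, then $\|f^2\|_{2s}=\|f\|_s^2$, so $u$ has the form \eqref{bubble} by Theorem \ref{product}. Conversely, for such $u$ both sides of (2) equal $e^{\B(u)}$.

(3) Define $u_\varepsilon$ by $e^{su_\varepsilon}=f_\varepsilon:=\varepsilon+\xi_1^2$, $0<\varepsilon<1$. The norms $\|f_\varepsilon\|_s$ are bounded, and $f_\varepsilon^\theta\to|\xi_1|^{2\theta}$ uniformly as $\varepsilon\to0$. If $\|f_\varepsilon^\theta\|_{\theta s}$ stayed bounded, then $|\xi_1|^{2\theta}$ would belong to $H^{\gamma'}(\s^n)$.

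Use $x_1=\xi_1$ as one of the local coordinates near a point of $\{\xi_1=0\}$, and multiply by a product of cutoff functions. We would obtain $\chi(x_1)|x_1|^{2\theta}\in H^{\gamma'}(\R)$ for some $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. Since $2\theta$ is not an even integer, the Fourier transform of this function is asymptotic to a nonzero multiple of $|y|^{-2\theta-1}$ at infinity. So it belongs to $H^{\gamma'}(\R)$ only if $\gamma'<2\theta+\frac12$, contrary to our assumption.
\end{proof}

\section*{Appendix A: Proof of \eqref{refined}}

For $F_i\in\D$ we have the finite sum
\[
T(F_1,F_2,F_3)=\sum_{j_1,j_2,j_3}\int_{\R^n}\Delta_{j_1}F_1\,\Delta_{j_2}F_2\,\Delta_{j_3}F_3\,dx .
\]
By symmetry it is enough to bound the sum of the absolute values of the terms with $j_1\le\min(j_2,j_3)$. The three frequencies must add up to zero, so such a term vanishes unless $|j_2-j_3|\le3$. Since $s_1>0$,
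\[
\sum_{j_1\le j_2}\|\Delta_{j_1}F_1\|_{L^\infty}\le C\,2^{j_2s_1}[F_1].
\]
Put $c_{i,j}=2^{j(\frac n2-s_i)}\|\Delta_jF_i\|_{L^2}$. By Plancherel's theorem, $\sum_jc_{i,j}^2\le C\|F_i\|^2$. Because $s_1=(\frac n2-s_2)+(\frac n2-s_3)$, the sum in question is at most
\begin{align*}
C[F_1]\sum_{|j_2-j_3|\le3}2^{j_2s_1}\|\Delta_{j_2}F_2\|_{L^2}\|\Delta_{j_3}F_3\|_{L^2}
&\le C[F_1]\sum_{|j_2-j_3|\le3}c_{2,j_2}c_{3,j_3}\\
&\le C[F_1]\|F_2\|\|F_3\| .
\end{align*}
This proves \eqref{refined}. \qed

\end{document}
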